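\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\fX}{\mathfrak X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bO}{\mathbb O}
\newcommand{\bD}{\mathbb D}
\newcommand{\bT}{\mathbb T}
\newcommand{\bL}{\mathbb L}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\rH}{\mathrm H}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\Loc}{\mathrm{Loc}}
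\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\Spf}{\mathrm{Spf}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\begin{document}

\title[Local systems and the reduction modulo $p^2$]{$p$-adic local systems and the reduction modulo $p^2$ in the semi-stable case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fX$ be a proper semi-stable formal scheme over $\cO_C$ with generic fiber $X$. We prove that the $p$-adic local systems of given rank on $X$ are determined by a bounded thickening of the special fiber. Namely, we show (1) that for $p>4r+3$, the category of $\Zp$-local systems of rank at most $r$ on $X$, together with their Betti numbers, depends only on the log-scheme $\fX$ modulo $p^2$, and (2) that for every $p$ and every compact $p$-adic Lie group $G$, the set of continuous homomorphisms $\pi_1(X)\to G$ depends only on $\fX$ modulo $p^N$, for an explicit $N$ depending on $G$ alone. No smallness, liftability or Hodge-theoretic condition is imposed.
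\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
A basic problem of $p$-adic Hodge theory is to read off the topology of the generic fiber $X$ from the reduction of a model $\fX$. For a smooth proper scheme, Grothendieck's specialization theorem \cite{SGA1} does this for the prime-to-$p$ quotient of the fundamental group. For $p$-adic cohomology one has the comparison theorems, in the integral form of Bhatt--Morrow--Scholze \cite{BMS} and \v Cesnavi\v cius--Koshikawa \cite{CK}. For $p$-adic representations of the fundamental group, the main tool is the $p$-adic Simpson correspondence of Faltings \cite{Fal}; see \cite{AGT,Heu25} and the survey \cite{Bha}. Its integral version for small objects is due to Min--Wang \cite{MW} in the smooth case and to Sheng--Wang \cite{SW} in the semi-stable case. It describes a small local system by a Higgs bundle on the formal scheme $\fX$, so it involves $\fX$ to infinite order. In this paper we ask how much of $\fX$ the local systems really depend on.

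Two kinds of answers are known. The first concerns finite coefficients. By Krasner's lemma, in the forms given by Deligne \cite{Del}, Fontaine \cite{Fon} and Abbes--Saito \cite{AS}, a covering of bounded ramification depends on a finite thickening only; compare Kisin's local constancy theorem \cite{Kis}. Recently, Hahn--Levy--Senger \cite{HLS} proved that for smooth $\fX$ the cohomology of $X$ modulo $p^c$ is a functor of $\fX$ modulo $p^j$, with $j$ depending only on $c$ and the dimension. In these results the thickening grows with $c$, and nothing is obtained in the limit. The second kind of answer is the non-abelian crystalline comparison \cite{Ols,AIK}. It treats pro-unipotent completions, possibly relative to a crystalline local system, after extending scalars to a period ring. Thus it sees formal neighborhoods of certain points in the space of representations.

We show that one thickening suffices for \emph{all} $\Zp$-local systems of a given rank, and that for large $p$ the reduction modulo $p^2$ is enough.

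\subsection{Main results}
We use the notations of \S\ref{ssec:notation}. Throughout, $\fX$ and $\fX'$ are connected proper semi-stable formal schemes over $\cO_C$, with generic fibers $X$ and $X'$ and \'etale fundamental groups $\pi$ and $\pi'$. We write $\fX_N$ for the reduction of $\fX$ modulo $p^N$, as a log-scheme over $\cO_C/p^N$. If $\fX$ and $\fX'$ are smooth, a morphism $\fX'_N\to\fX_N$ is just a morphism of $\cO_C/p^N$-schemes. A $\Zp$-local system is a finite free $\Zp$-module with a continuous action of the fundamental group.

\subsubsection{Local systems}
Our first result is the following.

\begin{thm}\label{thm:p2}
Suppose that $\fX'_2\cong\fX_2$ and that $p>4r+3$. Then there is an equivalence $\bL\mapsto\bL'$ between the categories of $\Zp$-local systems of rank at most $r$ on $X$ and on $X'$, with the following properties.
\begin{enumerate}
\item It is the identity on the underlying $\Zp$-modules and linear maps. It commutes with the tensor products that stay within the category.
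\item The images of $\pi$ and of $\pi'$ in $\GL(\bL/p)=\GL(\bL'/p)$ are equal.
\item For every $i$, we have $\dim\rH^i(X,\bL[\frac1p])=\dim\rH^i(X',\bL'[\frac1p])$.
\end{enumerate}
\end{thm}

For example, the theorem applies to any two smooth proper liftings to $\mathrm W(k)$ of a given scheme over $\mathrm W_2(k)$. Such liftings need not belong to a connected family in characteristic $0$.

For a finite group $Q$, let $\ell(Q)$ be the least length of a subnormal series with elementary abelian quotients of a Sylow $p$-subgroup of $Q$. Let $\Loc_\ell(X)$ be the category of $\Zp$-local systems whose monodromy group $Q$ modulo $p$ satisfies $\ell(Q)\le\ell$. It is stable under sums, tensor products and duals. It contains every local system of rank at most $2^\ell$, as one sees by filtering the unitriangular group $1+\mathfrak n$ by the subgroups $1+\mathfrak n^{2^j}$.

\begin{thm}\label{thm:tensor}
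Let $p$ be any prime, and suppose that $\fX'_N\cong\fX_N$ with $N\ge2\ell+8$. Then there is a tensor equivalence $\Loc_\ell(X)\simeq\Loc_\ell(X')$ with the properties (1), (2) and (3) above. Moreover, the monodromy groups of $\bL$ and $\bL'$ have the same Zariski closure in $\GL(\bL[\frac1p])$.
\end{thm}

\begin{rmk}
The bounds do not involve the dimension or the Betti numbers of $X$, or the ramification of a field of definition. In contrast with \cite{MW,SW}, the local systems need not be small, and $\fX$ need not lift to a thickening of $\cO_C$. In contrast with the results for finite coefficients, the local systems may be infinitely ramified along the special fiber.
\end{rmk}

\subsubsection{Lie quotients of the fundamental group}
Recall that every compact $p$-adic Lie group has an open normal subgroup which is a uniform pro-$p$ group \cite[Ch.~8]{DDMS}.

\begin{thm}\label{thm:Lie}
Let $G$ be a compact $p$-adic Lie group and $H$ an open normal uniform subgroup. If $\fX'_N\cong\fX_N$ with $N\ge2\ell(G/H)+10$, then there is a bijection
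\[\Hom_{\mathrm{cts}}(\pi,G)\cong\Hom_{\mathrm{cts}}(\pi',G)\]
which commutes with conjugation by $G$ and matches the surjections on both sides.

In particular, the uniform pro-$p$ quotients of $\pi$, of all dimensions, are determined by $\fX$ modulo $p^{10}$.
\end{thm}

\begin{rmk}
We do not prove that $\pi\cong\pi'$, and we do not know whether this follows from a congruence modulo a universal power of $p$. Nor do we treat torsion local systems of large exponent which have no presentation by $\Zp$-local systems. We make no claim that the constants are optimal.
\end{rmk}

\subsubsection{Pull-back along a morphism modulo $p^N$}
The above theorems come from a functorial statement with larger coefficients.

\begin{thm}\label{thm:pullback}
There is a complete algebraically closed extension $L$ of $\Qp$, depending only on $C$, with the following property. For $N\ge2\ell+8$, every morphism $f:\fX'_N\to\fX_N$ induces a rank-preserving tensor functor $f^*$ from $\Loc_\ell(X)$ to the category of $\cO_L$-local systems on $X'$. If $f$ is the reduction of $\widetilde f:\fX'\to\fX$, then $f^*\bL\cong\widetilde f^*\bL\otimes\cO_L$.
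\end{thm}

\begin{rmk}
An extension of scalars is to be expected here, for the reason pointed out by Serre. If $E$ is an elliptic curve with supersingular reduction, the endomorphisms of $E$ modulo $p^N$ span a quaternion algebra which cannot act on $\rH^1(E,\Qp)$. Accordingly, the equivalences over $\Zp$ depend on a choice, namely that of a linear projection $L\to\Qp$. We do not assert that they respect Galois actions or compositions of congruences.
\end{rmk}

The proofs have three steps. First, we form a quotient $X_{(n)}$ of $X$ by identifying points that are congruent beyond $p^n$. It depends only on $\fX_N$ for $N>n$, and the fibers of $X\to X_{(n)}$ are open polydiscs.

Second, we take for $L$ another untilt of $C^\flat$, and replace the sheaf $\widehat\cO_X^+$ of the Simpson correspondence by the corresponding untilt $\bO^+$ of $\widehat\cO_X^{\flat,+}$. The local decompletion is as in \cite{Fal,SW}, but it now produces a $q$-difference equation instead of a Higgs field, and this equation can be solved on a disc of controlled radius. Hence $\bL\otimes\bO^+$ descends to $X_{(n)}$, although $\bL$ itself in general does not. The primitive comparison theorem turns the descended object into a local system on $X'$. The relation between such period sheaves and connections is well known; see \cite{BMS,MT} and the recent works \cite{CLWYZ,ALRS}. What we need is a bound on the radius and on the size of the solution, for non-commutative coefficients.

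Third, we apply this to a universal representation and obtain an isomorphism $g$ between Banach group algebras of $\pi'$ and $\pi$ over $L$. Our estimates show that $g$ is close to being defined over $\Qp$. A non-linear average of $g$ is then defined over $\Qp$, and it still respects products, coproducts and cohomology jump loci.

\subsection{Organization}
In \S\ref{sec:setup} we define $X_{(n)}$ and the depth of a covering. In \S\ref{sec:period} we introduce the period sheaf and prove its Poincar\'e Lemma. The local calculations are in \S\ref{sec:local}. In \S\ref{sec:global} we prove Theorem \ref{thm:pullback}, and then deduce the other three theorems.

\subsection{Notations}\label{ssec:notation}
Let $C$ be the completed algebraic closure of a complete discretely valued extension of $\Qp$ with perfect residue field. Following \cite{CK}, a formal scheme over $\cO_C$ is \emph{semi-stable} if \'etale locally it has an \'etale map, called a chart, to
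\[\Spf\ \cO_C\langle T_0,\dots,T_s,T_{s+1}^{\pm1},\dots,T_d^{\pm1}\rangle/(T_0\cdots T_s-p^e).\]
Every $p$-torsion free $p$-adic formal scheme carries the log-structure $\cO\cap\cO[\frac1p]^\times$, and its reductions carry the pulled-back log-structure.

We write norms additively, as valuations $v$ with $v(p)=1$. This also applies to operator norms. A map is \emph{contractive} if it does not decrease valuations. Numerical parameters are rational, and $p^b$ denotes an element of valuation $b$. Put
\[\kappa=\tfrac1{p-1},\qquad\text{so that}\qquad p\kappa=1+\kappa\quad\text{and}\quad v(j)\le v(j!)\le(j-1)\kappa\ \text{ for }j\ge1.\]
For an element $y$ of the tilt of a perfectoid field of characteristic $0$, we have
\begin{equation}\label{equ:sharp}
v(y^\sharp-1)=v(y-1)\qquad\text{if }0\le v(y-1)<p\kappa.
\end{equation}
Indeed, this is clear when $v(y-1)<1$. One reduces to that case by extracting $p$-th roots, since $v(u^p-1)=p\,v(u-1)$ for $v(u-1)<\kappa$.

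Fix $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)\in C^\flat$. Let $\bT=\{|T|=1\}$ be the torus and $\bT_\infty\to\bT$ its perfectoid covering with group $\Gamma=\gamma^{\Zp}$, where $\gamma(T^\flat)=\epsilon T^\flat$. Sheaves and torsors are taken in the $v$-topology \cite{Sch17}, and groups act on torsors from the left. We write $\widetilde X$ for the limit of the pointed connected finite \'etale coverings of $X$.

We use the following theorem of Scholze \cite[Th.~1.1 and Th.~5.1]{Sch13}. If $Y$ is smooth and proper over $C$ and $\mathbb M$ is an $\Fp$-local system, then $\rH^i(Y,\mathbb M)$ is finite, it vanishes for $i>2\dim Y$, and
\begin{equation}\label{equ:primitive}
\rH^i(Y,\mathbb M)\otimes\cO_C/p\to\rH^i(Y,\mathbb M\otimes\cO^+/p)\quad\text{is an almost isomorphism.}
\end{equation}

\section{Basic set-up}\label{sec:setup}

\subsection{Points modulo $p^n$}
The strictly totally disconnected perfectoid spaces $S=\Spa(R,R^+)$ over $C$ form a basis of the $v$-topology. Their connected components have the form $\Spa(C',C'^+)$ with $C'$ algebraically closed \cite[\S7]{Sch17}. Thus $R^+/p^b$ is the ring of sections of a sheaf on a profinite set with strictly henselian stalks, and every \'etale covering of $\Spf(R^+)$ splits. Open coverings of $S$ split as well, so $X(S)=\fX(R^+)$. Each element of this set is a morphism of log formal schemes in a unique way.

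\begin{dfn}
For $n\ge0$, let $X_{(n)}$ be the $v$-sheaf associated to the presheaf
\[S\mapsto\varinjlim_{b\to n^+}\Hom(\Spec(R^+/p^b),\fX_b)\]
on strictly totally disconnected spaces, where the morphisms are those of log-schemes over $\cO_C/p^b$. Let $\spe_n:X\to X_{(n)}$ be the reduction map.
\end{dfn}

For $N>n$, the sheaf $X_{(n)}$ is by definition a functor of $\fX_N$. Let $\bD^d_S(n)$ be the open polydisc over $S$ which is the union of the closed polydiscs $\{v(z_1),\dots,v(z_d)\ge b\}$ for $b>n$.

\begin{lem}\label{lem:fibers}
Every morphism $\Spec(R^+/p^b)\to\fX_b$ lifts to a point of $X(S)$. In particular, $\spe_n$ is surjective. For $x\in X(S)$, there are isomorphisms
\[S\times_{X_{(n)}}X\cong\bD^d_S(n),\]
compatible with varying $n\ge0$, under which $x$ is the zero section.
\end{lem}
\begin{proof}
Since \'etale coverings split, we may decompose $S$ and assume that the given morphism factors through one chart. For the same reason, the monoid of global sections of the log-structure of $\Spec(R^+/p^b)$ is $(R^+\cap R^\times)/(1+p^bR^+)$. The morphism sends $T_0,\dots,T_d$ to classes in this monoid, and the product of the first $s+1$ of them is $p^e$. Lift the classes of $T_1,\dots,T_d$ to elements $t_1,\dots,t_d\in R^+\cap R^\times$. Then $t_0=p^e/(t_1\cdots t_s)$ lifts the class of $T_0$. By \'etaleness, $(t_0,\dots,t_d)$ determines a lifting of the morphism.

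In the same way, the set of all liftings is parametrized bijectively by $T_i=t_i(1+z_i)$ with $z_1,\dots,z_d\in p^bR^+$. This remains true over every $S'\to S$, and sheafification commutes with fiber products.
\end{proof}

\subsection{The depth of a covering}
The following notion is modeled on the logarithmic ramification filtration of \cite{AS}.

\begin{dfn}
A finite \'etale covering of $X$ has \emph{depth at most $n$} if it is split on the fiber $\bD^d_S(n)$ of $\spe_n$ through every point with values in $S=\Spa(C',\cO_{C'})$, where $C'$ is algebraically closed.
\end{dfn}

These coverings correspond to the finite sets with an action of a certain quotient $\pi^{[n]}$ of $\pi$. We say that a homomorphism has depth at most $n$ if it factors through $\pi^{[n]}$.

\begin{lem}\label{lem:finite descent}
\begin{enumerate}
\item Let $S$ be a $v$-sheaf over $C$. A finite \'etale covering of $\bD^d_S(n)$ which is split on all geometric fibers is, in a unique way, the pull-back of its restriction to the zero section.
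\item The functor $\spe_n^*$ is an equivalence from the finite locally constant sheaves on $X_{(n)}$ to the coverings of $X$ of depth at most $n$.
\end{enumerate}
\end{lem}
\begin{proof}
For Item (1): Uniqueness holds because the geometric fibers are connected. So we may assume that $S$ is strictly totally disconnected, and we may replace the open polydisc by a closed one. Finite \'etale coverings of an affinoid do not depend on the ring of integral elements. Hence the covering is split over each connected component of $S$. By \cite[Prop.~11.23]{Sch17}, it is split over an open and closed neighborhood of that component.

For Item (2): Finite $v$-locally constant sheaves on $X$ are the same as finite \'etale coverings \cite[Prop.~9.7 and Lem.~15.6]{Sch17}. The assertion is local on $X_{(n)}$, so it follows from Item (1) and Lemma \ref{lem:fibers}.
\end{proof}

Let $f:\fX'_N\to\fX_N$ be a morphism. We always choose the base points $x'\in X'(C)$ and $x\in X(C)$ so that $f(x')=x$ modulo $p^N$, which is possible by Lemma \ref{lem:fibers}. For $n<N$, Lemma \ref{lem:finite descent} gives a homomorphism
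\begin{equation}\label{equ:finite level}
f_*:\pi'^{[n]}\to\pi^{[n]}.
\end{equation}
It is an isomorphism if $f$ is.

\section{The period sheaf}\label{sec:period}

\subsection{Small torsors}
Put $\tau=\frac54\kappa$, so that $\kappa<\tau<p\kappa$. Choose $\varpi\in C^\flat$ with $|\varpi|^\tau=|\epsilon-1|$. For an affinoid perfectoid $S=\Spa(R,R^+)$ over $C$, put
\[\cO_L=\mathrm W(\cO_{C^\flat})/(p-[\varpi]),\qquad\bO^+(S)=\mathrm W(R^{\flat,+})/(p-[\varpi]),\qquad\bO=\bO^+[\tfrac1p].\]
Thus $L=\cO_L[\frac1p]$ is an untilt of $C^\flat$, and $\bO^+$ is the integral structure sheaf of the untilt of $S$ over $L$.

For $\alpha\in\bZ[\frac1p]$, let $q^\alpha\in\cO_L$ be the image of $[\epsilon^\alpha]$. By \eqref{equ:sharp} and the inequality $\tau>\kappa$, we have
\begin{equation}\label{equ:q}
v(q^j-1)=\tau+v(j)\quad(j\in\bZ),\qquad v(q^\alpha-1)\le\tau/p\quad(\alpha\notin\bZ).
\end{equation}
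Let $U\in\bO^+(\bT_\infty)$ be the image of $[T^\flat]$. By tilting,
\[\bO^+(\bT_{\infty,S})=\bO^+(S)\langle U^{\pm1/p^\infty}\rangle,\qquad\gamma(U^\alpha)=q^\alpha U^\alpha.\]
The valuation on $C^\flat$ coming from $L$ is $\tau/(p\kappa)>1/p$ times the one coming from $C$. Hence, on $\bT_\infty$,
\begin{equation}\label{equ:radius}
v(T-1)\ge\beta\ \Longrightarrow\ v(U-1)\ge\beta/p\qquad(0<\beta\le1).
\end{equation}

\begin{dfn}
A \emph{coefficient algebra} is an associative $\cO_L$-algebra $\Lambda$ whose underlying module is the $p$-adic completion of a free module. We put $\bO_\Lambda=\Lambda\hot_{\cO_L}\bO^+$, and $\mathbb G_b=1+p^b\bO_\Lambda\subset\bO_\Lambda^\times$ for $b>0$.
\end{dfn}

The next lemma is a variant of the properties of the universal covering used in \cite{Heu22}.

\begin{lem}\label{lem:acyclic}
\begin{enumerate}
\item We have $\rH^0(\widetilde X,\bO_\Lambda)=\Lambda$.
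\item Let $Z$ be an affinoid perfectoid space or $\widetilde X$, and let $0<b'<b$. Then every $\mathbb G_b$-torsor on $Z$ becomes trivial after push-out to $\mathbb G_{b'}$.
\end{enumerate}
\end{lem}
\begin{proof}
For suitable arbitrarily small $e>0$, a power of Frobenius identifies the sheaf $\bO^+/p^e=\cO^{\flat,+}/\varpi^e$ with $\cO^+/p$. So $\rH^1(Z,\bO^+/p^e)$ is almost zero. For affinoid perfectoid $Z$ this is \cite[Prop.~8.8]{Sch17}. For $\widetilde X$ it follows from \eqref{equ:primitive} by passing to the limit, and this also shows that $\rH^0(\widetilde X,\bO^+/p^e)$ is almost $\cO_L/p^e$. By d\'evissage and completeness, $\cO_L\to\rH^0(\widetilde X,\bO^+)$ is an almost isomorphism. It is an isomorphism because the target is torsion free. This gives Item (1).

As $Z$ is quasi-compact and quasi-separated, $\rH^1(Z,\bO_\Lambda/p^e)$ is almost zero too. Choose $e\le b'$ as above, and $0<\eta<\min(e/2,b-b')$. The map
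\[\mathbb G_b/\mathbb G_{b+e}\to\mathbb G_{b-\eta}/\mathbb G_{b+e-\eta}\]
is multiplication by $p^\eta$ on $\bO_\Lambda/p^e$, so it kills $\rH^1$. Thus the push-out of our torsor to $\mathbb G_{b-\eta}$ has a section modulo $\mathbb G_{b+e-\eta}$. The liftings of this section form a $\mathbb G_{b+e-\eta}$-torsor, and we repeat the argument. The approximate sections so obtained converge to a section of the push-out to $\mathbb G_{b'}$.
\end{proof}

\subsection{Poincar\'e's Lemma}
The following is a special case of known calculations with period sheaves, cf.\ \cite{LB}. We include the short proof.

\begin{prop}\label{prop:Poincare}
For every affinoid perfectoid $S$, we have
\[\rH^0(\bD^d_S(n),\bO_\Lambda)=\bO_\Lambda(S)\qquad\text{and}\qquad\RG(\bD^d_S(n),\bO)=\bO(S).\]
Consequently $\spe_{n*}\bO_\Lambda=\bO_\Lambda$ and $\mathrm R\spe_{n*}\bO=\bO$. The functor $\spe_n^*$ is fully faithful on $\bO_\Lambda^\times$-torsors and on finite locally free $\bO^+$-modules.
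\end{prop}
\begin{proof}
By the Leray spectral sequence we may take $d=1$. Let $D\subset D'=\{v(z)\ge v(c)\}$ be closed discs about $0$ of different radii. Put $T=1+z/c$. Then $D\subset\{v(T-1)\ge\beta\}\subset\bT_S\subset D'$ for some $\beta>0$.

By \eqref{equ:q}, the $\Gamma$-invariants of $\bO_\Lambda(\bT_{\infty,S})$ are $\bO_\Lambda(S)$. Moreover $\rH^i(\bT_S,\bO)=0$ for $i\ge2$, and $\rH^1(\bT_S,\bO)$ is the cokernel of $\gamma-1$ on $\bO(S)\langle U^{\pm1}\rangle$. An element $\sum c_jU^j$ of this ring is the image under $\gamma-1$ of
\[c_0\frac{\log U}{\log q}+\sum_{j\ne0}c_j\frac{U^j-1}{q^j-1}.\]
This series converges above $D$, because the functions $(U^j-1)/j$ are uniformly bounded there by \eqref{equ:radius}. So the restriction from $D'$ to $D$ takes values in the constants on $\rH^0$, and it is zero on $\rH^i(-,\bO)$ for $i>0$. Now pass to the limit over the closed discs. The consequences follow from Lemma \ref{lem:fibers}.
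\end{proof}

\section{Local trivializations}\label{sec:local}

\subsection{Decompletion}
We use the following form of the Tate--Sen argument twice, once over $L$ and once in characteristic $p$.

\begin{lem}\label{lem:decompletion}
Let $E$ be a Banach algebra, not necessarily commutative, over a non-archimedean field. Let $\gamma$ act on $E\langle U^{\pm1/p^\infty}\rangle$ by $\gamma(U^\alpha)=q^\alpha U^\alpha$, where $\alpha\mapsto q^\alpha$ is a character with values in the scalars of valuation $0$. Assume that $v(q^\alpha-1)\le c$ for all $\alpha\notin\bZ$.

If $v(\Phi-1)\ge a>c$, then there is an element $B$ with $v(B-1)\ge a-c$ such that $\Phi'=\gamma(B)\Phi B^{-1}$ lies in $E\langle U^{\pm1}\rangle$ and $v(\Phi'-1)\ge a$. If $\Phi-1$ has coefficients in a closed two-sided ideal of $E$, then so does $B-1$.
\end{lem}
\begin{proof}
Write $\Phi=1+\Phi_0+\Phi_1$, where $\Phi_0$ has integral and $\Phi_1$ has non-integral exponents. Solve $\gamma(y)-y=-\Phi_1$ term by term, so that $v(y)\ge v(\Phi_1)-c>0$. Then
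\[(1+\gamma(y))\,\Phi\,(1+y)^{-1}=1+\big(\Phi_0+\gamma(y)(\Phi-1)\big)(1+y)^{-1}.\]
This differs from $1+\Phi_0$ by a term of valuation at least $v(\Phi_1)+a-c$. Iterate, and let $B$ be the product of the factors $1+y$.
\end{proof}

\subsection{Small torsors on a polydisc}

\begin{thm}\label{thm:local}
Assume that
\begin{equation}\label{equ:parameters}
\kappa\le\beta\le1\qquad\text{and}\qquad\kappa<a'<a+\beta-1-\tau.
\end{equation}
Let $S$ be a $v$-sheaf over $C$ and let $\cP$ be a torsor under $1+p^a\bO_\Lambda$ on $\bD^d_S(n)$. Then, over $\bD^d_S(n+\beta)$, the push-out of $\cP$ to $1+p^{a'}\bO_\Lambda$ is in a unique way the pull-back of its restriction to the zero section.
\end{thm}
\begin{proof}
Uniqueness follows from Proposition \ref{prop:Poincare}. The restriction of $\cP$ to $\{z_1=0\}$ satisfies the same hypothesis as $\cP$. So we may treat one coordinate at a time, with no accumulation of losses, and assume $d=1$. By uniqueness we may assume that $S$ is affinoid perfectoid. After exhausting and rescaling the discs, it suffices to show that a torsor on $\bT_S$ becomes trivial, after push-out, on $D=\{v(T-1)\ge\beta\}$.

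Put $E=\bO_\Lambda(S)$. Decrease $a$ slightly, keeping \eqref{equ:parameters}. By Lemma \ref{lem:acyclic}, the torsor then has a section on $\bT_{\infty,S}$. Note that $a'<a-\tau/p$. By Lemma \ref{lem:decompletion}, the push-out has a section $s$ on $\bT_{\infty,S}$ with
\[\gamma(s)=\Phi s,\qquad\Phi\in1+p^aE\langle U^{\pm1}\rangle.\]
In view of \eqref{equ:radius}, it is enough to find
\[P\in1+p^{a'}E\Big\langle\frac{U-1}{p^{\beta/p}}\Big\rangle\qquad\text{with}\qquad\gamma(P)\Phi=P,\]
for then $Ps$ is $\Gamma$-invariant and descends to $D$.

Put $[j]=\frac{q^j-1}{q-1}$, so that $v([j])=v(j)$. Put
\[\partial=\frac{\gamma-1}{(q-1)U}\qquad\text{and}\qquad A=\frac{\Phi^{-1}-1}{(q-1)U}\in p^{a-\tau}E\langle U^{\pm1}\rangle.\]
Our equation reads $\partial P=PA$. We have $\partial(FG)=F\partial(G)+\partial(F)\gamma(G)$. So the equation implies $\partial^jP=PA_j$, where $A_0=1$ and $A_{j+1}=\partial A_j+A\gamma(A_j)$. We therefore define
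\[P=\sum_{j\ge0}A_j(1)\,e_j,\qquad e_j=\frac{(U-1)(U-q)\cdots(U-q^{j-1})}{[1][2]\cdots[j]}.\]

We first estimate this series on the disc $v(U-1)\ge\beta/p$. The disc contains all $q^i$, since $\beta/p<\tau$. For $j\ge1$ we get
\[v(e_j)\ge j\beta/p-v(j!)\ge\kappa+j(\beta/p-\kappa).\]
By induction, $A_j$ is a $\bZ[q]$-linear combination of products $\prod_i\gamma^{m_i}\partial^{l_i}(A)$ with $\sum_i(l_i+1)=j$. The operator $\partial^l$ on $E\langle U^{\pm1}\rangle$ is divisible by $[1]\cdots[l]$. So each such product contributes to $P$ a term of valuation at least $\kappa+\sum_ic(l_i)$, where
\[c(l)=a-\tau+v(l!)+(l+1)(\beta/p-\kappa).\]
Put $t=\lfloor l/p\rfloor$. We have $l+1\le p(t+1)$ and $-1\le\beta-p\kappa<0$. Hence
\[c(l)\ge(a-\tau+\beta-1-\kappa)+(v(l!)-t)\ge(a'-\kappa)+(v(l!)-t).\]
Thus $c(l)\ge a'-\kappa>0$ for all $l$, and $c(l)\to\infty$. It follows that the series converges and that $v(P-1)\ge a'$.

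It remains to check the equation. The points $q^m$, $m\ge0$, are distinct. On the set of these points there is a unique solution $P_0$ with $P_0(1)=1$, and it satisfies $(\partial^jP_0)(1)=A_j(1)$. Since $\partial e_j=e_{j-1}$, Newton's interpolation formula gives $P_0(q^m)=P(q^m)$. So the analytic function $\gamma(P)\Phi-P$ has infinitely many zeros on a closed disc, and it vanishes.
\end{proof}

\subsection{Finite coverings of a polydisc}
We need bounds on the depth which involve only the monodromy group. They are of the same type as Fontaine's ramification bound \cite{Fon}.

\begin{prop}\label{prop:depth}
Let $Q$ be a finite quotient of $\pi$.
\begin{enumerate}
\item The depth of $\pi\to Q$ is at most $p\kappa\,\ell(Q)\le2\ell(Q)$.
\item Suppose that a Sylow $p$-subgroup of $Q$ embeds in $1+I$, where $I$ is a finite non-unital $\Fp$-algebra with $I^k=0$ and $2\le k\le p$. Then the depth is at most $1+(k-1)\kappa$.
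\end{enumerate}
\end{prop}

We prove two lemmas first. Call $n$ a \emph{splitting bound} for a finite group if, over every complete algebraically closed $C'\supset C$, each torsor under this group on the closed unit disc is trivial on the open disc $v(z)>n$. By rescaling, the same then holds for torsors on the open unit disc.

\begin{lem}\label{lem:unipotent}
For $I$ as in Proposition \ref{prop:depth}(2), the number $1+(k-1)\kappa$ is a splitting bound for every subgroup of $1+I$.
\end{lem}
\begin{proof}
A torsor is split if an induced torsor is split, so it suffices to treat $H=1+I$. Let $Y$ be an $H$-torsor on the closed unit disc, and put $T=1+z$. In this proof $U$ stands for $T^\flat$. Let $R=C'^\flat\langle U^{\pm1/p^\infty}\rangle$ be the tilt of the ring of $\bT_\infty$, and let $R'$ be the $H$-Galois $R$-algebra defined by $Y$. The actions of $H$, of $\gamma$ and of the Frobenius $\varphi$ on $R'$ commute. We have $v(\epsilon-1)=p\kappa$, and $v(\epsilon^\alpha-1)\le\kappa$ for $\alpha\notin\bZ$.

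Choose a basis $(b_i)$ of $\Fp\oplus I$ adapted to the filtration by the powers of $I$, with degrees $d_i\in[0,k-1]$. For $\mu\ge0$, put
\[w_\mu\Big(\sum b_i\otimes y_i\Big)=\min_i\,(v(y_i)+\mu d_i)\qquad\text{on }(\Fp\oplus I)\otimes R'.\]
This is submultiplicative, and $w_0\ge w_\mu-(k-1)\mu$. Since $k-1<p$, we can choose $\mu>\kappa$ and $b$ such that
\[p(k-1)\mu<b<p^2\kappa,\]
with $b/p$ as close to $(k-1)\kappa$ as we like.

\textbf{Step 1.} By the additive Hilbert 90 and d\'evissage, there is $Z\in1+I\otimes R'$ with $\sigma(Z)=Z\sigma$ for all $\sigma\in H$. Replacing $Z$ by $\varphi^{-j}(Z)$ for large $j$, we may assume that $w_\mu(Z-1)>\kappa$. The elements
\[\Phi=\gamma(Z)Z^{-1}\qquad\text{and}\qquad F=\varphi(Z)Z^{-1}\]
lie in $1+I\otimes R$. Replace $Z$ by $BZ$, with $B$ given by Lemma \ref{lem:decompletion}. Then $\Phi$ has integral exponents and $w_\mu(Z-1)>0$. After multiplying $Z$ on the left by a constant, we may also assume that $Z$ takes the value $1$ at some point above $U=1$. Then $F(1)=1$.

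We have $\gamma(F)\Phi=\varphi(\Phi)F$. The part $F_1$ of $F$ with non-integral exponents satisfies the same equation. If $F_1\in I^j\otimes R$, this gives $\gamma(F_1)\equiv F_1$ modulo $I^{j+1}$, and hence $F_1\in I^{j+1}\otimes R$. So $F_1=0$. Finally, $w_{p\mu}(F)\ge0$, because $w_{p\mu}(\varphi(Z))=p\,w_\mu(Z)$.

\textbf{Step 2.} By Step 1, $F-1$ is the product of $U-1$ and an element with $w_{p\mu}\ge0$. On $D_\infty=\{v(U-1)\ge b\}\subset\bT_\infty$ we therefore have
\[w_0(F-1)\ge b-p(k-1)\mu>0.\]
So $Z_0=F^{-1}\varphi(F)^{-1}\varphi^2(F)^{-1}\cdots$ converges on $D_\infty$, and $\varphi(Z_0)=FZ_0$. Then $\chi=Z_0^{-1}Z$ is fixed by $\varphi$. It is thus a locally constant equivariant function with values in $H$, that is, a trivialization of $Y$ over $D_\infty$. It is characterized by the condition $w_0(Z-\chi)>0$.

\textbf{Step 3.} Since $p\kappa<b<p^2\kappa$, the stabilizer of $D_\infty$ in $\Gamma$ is $\Gamma^p$, and the other translates are disjoint from $D_\infty$. We have $\gamma^p(Z)=\Psi Z$ with $\Psi=\gamma^{p-1}(\Phi)\cdots\gamma(\Phi)\Phi$. As $\Phi$ has integral exponents, $w_\mu(\Psi-\Phi^p)\ge p\kappa$. Also $\Phi^p=1+(\Phi-1)^p=1$. Hence
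\[w_0(\Psi-1)\ge p\kappa-(k-1)\mu>0,\]
and so $\gamma^p(\chi)=\chi$. Therefore $Y$ is trivial on the image of $D_\infty$ in $\bT$.

This image contains the open disc $v(T-1)>1+b/p$. Indeed, such a $T$ has a $p$-th root with $v(T^{1/p}-1)>b/p$, because $b/p>\kappa$. Then $v(U^{1/p}-1)>b/p$ by \eqref{equ:sharp}, because $b/p<p\kappa$. Letting $b/p$ tend to $(k-1)\kappa$ finishes the proof.
\end{proof}

\begin{lem}\label{lem:Sylow}
A splitting bound for a Sylow $p$-subgroup of $Q$ is a splitting bound for $Q$.
\end{lem}
\begin{proof}
This is an instance of Dwork's transfer principle \cite[Ch.~9]{Ked}. Let $n$ be the bound, and let $Y$ be a $Q$-torsor on the closed unit disc over $C'$. Let $K$ be the completed residue field at the Gauss point, $C''$ its completed algebraic closure, and $t\in C''$ the image of $z$.

For $b>0$, Taylor expansion at $t$ gives a homomorphism $K\to C''\langle(z-t)/p^b\rangle$. On $\cO_K$ it is congruent modulo $p^b$ to the inclusion into $C''$. By Hensel's lemma, it extends to the maximal unramified extension of $K$. The latter has a pro-$p$ absolute Galois group, as the value group of $K$ is divisible. So over the disc $v(z-t)\ge b$, the torsor $Y$ is induced from a Sylow $p$-subgroup. Letting $b\to0$, we see that $Y$ is split on $v(z-t)>n$.

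Now $\cO(Y)$ is a free $C'\langle z\rangle$-module with a connection, whose horizontal sections are the locally constant functions. Thus $Y$ is split on a disc if and only if the connection has a full set of solutions there. The fundamental solution at a point $y$ is $\sum_jM_j(y)(z-y)^j/j!$, for certain matrices $M_j$ over $C'\langle z\rangle$. Since $v(M_j(0))\ge v(M_j(t))$, convergence on $v(z-t)>n$ implies convergence on $v(z)>n$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:depth}}]
By Lemma \ref{lem:unipotent} with $k=2$, the number $p\kappa$ is a splitting bound for elementary abelian $p$-groups. Splitting bounds add up in extensions of groups. With Lemmas \ref{lem:unipotent} and \ref{lem:Sylow}, we see that in both items the asserted number $n$ is a splitting bound for $Q$.

Consider the $Q$-torsor on a geometric fiber $\bD^d(0)$ of $\spe_0$. By Lemma \ref{lem:finite descent}(1), its restriction to $\bD^1(n)\times\bD^{d-1}(0)$ is pulled back from $\{0\}\times\bD^{d-1}(0)$. By induction on $d$, it is trivial on $\bD^d(n)$.
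\end{proof}

\section{The correspondence for congruent formal schemes}\label{sec:global}

Fix a morphism $f:\fX'_N\to\fX_N$ and base points $x,x'$ as in \S\ref{sec:setup}. From \S\ref{ssec:algebras} on, $f$ will be an isomorphism.

\subsection{Pull-back of representations}
Let $\Lambda$ be a coefficient algebra and $\rho:\pi\to\Lambda^\times$ a continuous homomorphism. Let $\cP(\rho)$ be the $\bO_\Lambda^\times$-torsor on $X$ which has a section $s$ on $\widetilde X$ with $\sigma(s)=\rho(\sigma)^{-1}s$ for $\sigma\in\pi$. It is \emph{framed}, that is, trivialized at $x$, by the value of $s$ at the base point of $\widetilde X$. By Lemma \ref{lem:acyclic}(1), $s$ is the only section on $\widetilde X$ extending the framing. So the framed torsor $\cP(\rho)$ determines $\rho$.

\begin{dfn}
Let $\rho':\pi'\to\Lambda^\times$ be a continuous homomorphism. We write $\rho'=f^*\rho$ if, for some $m<N$, there is a framed $\bO_\Lambda^\times$-torsor $\cQ$ on $X_{(m)}$ with framed isomorphisms
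\[\spe_m^*\cQ\cong\cP(\rho)\qquad\text{and}\qquad\spe_m^*f^*\cQ\cong\cP(\rho').\]
\end{dfn}

We may always increase $m$. By Proposition \ref{prop:Poincare}, $\rho$ determines $\cQ$, so $f^*\rho$ is unique if it exists. It follows from the definition that $f^*$ commutes with homomorphisms $\Lambda_1\to\Lambda_2$, and with the formation of tensor products $\rho_1\otimes\rho_2:\pi\to(\Lambda_1\hot\Lambda_2)^\times$. If $f$ is an isomorphism, then $\rho'=f^*\rho$ is equivalent to $\rho=(f^{-1})^*\rho'$.

\begin{prop}\label{prop:existence}
Assume \eqref{equ:parameters}. Suppose that the reduction $\bar\rho$ of $\rho$ modulo $p^a$ has depth at most $n$, where $n+\beta<N$. Then $f^*\rho$ exists, and
\[f^*\rho\equiv\bar\rho\circ f_*\pmod{p^{a'}},\]
where $f_*$ is the homomorphism \eqref{equ:finite level}.
\end{prop}
\begin{proof}
Choose $a''>a'$ which still satisfies \eqref{equ:parameters}, and put $m=n+\beta$. By Lemma \ref{lem:finite descent}, the finite torsor defined by $\bar\rho$ descends to a torsor $\mathcal T$ on $X_{(n)}$.

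Take a point of $X(S)$ with $S$ strictly totally disconnected, and a section $t$ of $\mathcal T$ over $S$. On the fiber $\bD^d_S(n)$, the sections of $\cP(\rho)$ congruent to $t$ modulo $p^a$ form a torsor under $1+p^a\bO_\Lambda$. It is trivial on the zero section, because the point lifts to $\widetilde X$. By Theorem \ref{thm:local}, $\cP(\rho)$ has a section on $\bD^d_S(m)$ congruent to $t$ modulo $p^{a''}$. By Proposition \ref{prop:Poincare}, two such sections differ by an element of $\mathbb G_{a''}(S)$. Hence $\cQ=\spe_{m*}\cP(\rho)$ is a torsor with $\spe_m^*\cQ=\cP(\rho)$, and $\cQ$ modulo $p^{a''}$ is induced from $\mathcal T$.

Pull $\cQ$ back to $\widetilde X'$. There $\mathcal T$ has a section $t'$ extending the framing. By Lemma \ref{lem:acyclic}(2), $\cQ$ has a section $s'$ on $\widetilde X'$ congruent to $t'$ modulo $p^{a'}$. After multiplying $s'$ by a constant in $1+p^{a'}\Lambda$, we may assume that it extends the framing. By Lemma \ref{lem:acyclic}(1), we have $\sigma(s')=\rho'(\sigma)^{-1}s'$ for a homomorphism $\rho':\pi'\to\Lambda^\times$. It is continuous, since it is given by a section of $\bO_\Lambda$ on the profinite fiber of $\widetilde X'$ above $x'$. By construction $\rho'=f^*\rho$, and the congruence holds.
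\end{proof}

\begin{prop}\label{prop:cohomology}
Suppose that $f$ is an isomorphism and that $\rho'=f^*\rho$, where $\Lambda=\Mat_r(\cO_L)$. Then $\rH^i(X,\rho)[\frac1p]\cong\rH^i(X',\rho')[\frac1p]$ for all $i$.
\end{prop}
\begin{proof}
Apply \eqref{equ:primitive} to a finite Galois covering which trivializes $\rho$ modulo $p^e$, for $e$ as in the proof of Lemma \ref{lem:acyclic}, and take derived invariants. This shows that $\RG(X,\rho)\to\RG(X,\rho\otimes\bO^+)$ is an almost isomorphism modulo $p^e$. By completeness, it is an isomorphism after inverting $p$. By Proposition \ref{prop:Poincare}, $\RG(X,\rho\otimes\bO)$ is the cohomology of the $\bO$-module on $X_{(m)}$ associated to $\cQ$. The same applies to $\rho'$, and $X'_{(m)}\cong X_{(m)}$.
\end{proof}

From now on we put
\[\delta=\tfrac98\kappa\qquad\text{and}\qquad a'=\tfrac12+\delta.\]
Condition \eqref{equ:parameters} then holds for $(a,\beta)=(3,1)$ and every $p$. It also holds for $(a,\beta)=(1,\frac12+\frac52\kappa)$ if $p\ge7$.

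\begin{proof}[\textbf{Proof of Theorem \ref{thm:pullback}}]
Let $\bL\in\Loc_\ell(X)$. Its monodromy group $Q$ modulo $p^3$ has $\ell(Q)\le\ell+2$, hence depth at most $2\ell+4$. So Proposition \ref{prop:existence} applies with $(a,\beta)=(3,1)$ and defines $f^*\bL$. The functors $-\otimes\bO^+$ on $\cO_L$-local systems and $\spe_m^*$ on finite locally free $\bO^+$-modules are fully faithful tensor functors, by Lemma \ref{lem:acyclic}(1) and Proposition \ref{prop:Poincare}. Hence $f^*$ is a tensor functor. If $\widetilde f$ lifts $f$, then $f\circ\spe_m=\spe_m\circ\widetilde f$, which gives the last assertion.
\end{proof}

\subsection{Descent of the coefficients}
The next lemma is inspired by the Riemannian center of mass \cite{Kar}, with a linear functional in the place of a probability measure.

In this subsection, Banach spaces over $\Qp$ have valuations in $\frac12\bZ$, and hence have orthogonal bases. Write $V_L=V\hot_{\Qp}L$. By the Hahn--Banach theorem, we can fix a contractive $\Qp$-linear map
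\[\lambda:L\to\Qp\qquad\text{with}\qquad\lambda(1)=1.\]
It induces contractive projections $\lambda:V_L\to V$. For a bounded map $\theta:V_L\to W_L$, put $\lambda(\theta)=\lambda\circ\theta|_V$. This operation commutes with composition, on either side, with maps defined over $\Qp$.

\begin{dfn}
An isometric isomorphism $g:V'_L\to V_L$ is \emph{nearly rational} if for every $y'\in V'$ there is $y\in V$ with $v(g(y')-y)\ge v(y')+\delta$.
\end{dfn}

\begin{lem}\label{lem:mean}
Let $g:V'_L\to V_L$ be nearly rational.
\begin{enumerate}
\item There is a unique isometric isomorphism $h:V'\to V$ such that $v(h-g)\ge\delta$ and $\lambda(\log(h^{-1}g))=0$. We call it the \emph{mean} of $g$.
\item Let $g_1,g_2$ be nearly rational, with means $h_1,h_2$. Let $\alpha':V'_1\to V'_2$ and $\alpha:V_1\to V_2$ be bounded maps with $g_2\alpha'=\alpha g_1$. Then $h_2\alpha'=\alpha h_1$.
\item The mean of $g_1\otimes g_2$ is $h_1\otimes h_2$.
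\end{enumerate}
\end{lem}
\begin{proof}
Since $\delta>\kappa$, the series $\log$ and $\exp$ converge in the range in question. If $v(u-1)\ge\delta$ and $v(u'-1)\ge\delta$, then the inequality $v(j)\le(j-1)\kappa$ gives
\begin{equation}\label{equ:log}
v\big(\log u'-\log u-(u'-u)\big)\ge v(u'-u)+\delta-\kappa.
\end{equation}

For the existence in Item (1): Put $h_0=\lambda(g)$. Then $v(h_0-g)\ge\delta$, so $h_0$ is an isometric isomorphism after extension to $L$. Applying $\lambda$, we see that it is one over $\Qp$. Define inductively
\[u_j=h_j^{-1}g,\qquad\eta_j=\lambda(\log u_j),\qquad h_{j+1}=h_j(1+\eta_j).\]
Then $v(u_{j+1}-u_j+\eta_j)\ge v(\eta_j)+\delta$. By \eqref{equ:log}, we get $v(\eta_{j+1})\ge v(\eta_j)+\delta-\kappa$. So the $h_j$ converge to a map with the required properties.

For Item (2): Let $h_1,h_2$ be any maps with these properties, and put $\theta_i=\log(h_i^{-1}g_i)$. Consider the operator $\Theta(\xi)=\theta_2\xi-\xi\theta_1$ on bounded maps $V'_{1,L}\to V'_{2,L}$. We have $v(\Theta)\ge\delta$, and the hypothesis says that $e^\Theta(\alpha')=h_2^{-1}\alpha h_1$. So
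\[\xi=h_2^{-1}\alpha h_1-\alpha'=\Big(\sum_{j\ge1}\frac{\Theta^{j-1}}{j!}\Big)\Theta(\alpha').\]
The operator in parentheses is congruent to $1$ modulo $p^{\delta-\kappa}$. Hence
\[v(\xi-\Theta(\alpha'))\ge v(\xi)+\delta-\kappa.\]
Now apply $\lambda$. We have $\lambda(\xi)=\xi$, while $\lambda(\Theta(\alpha'))=\lambda(\theta_2)\alpha'-\alpha'\lambda(\theta_1)=0$. Thus $v(\xi)\ge v(\xi)+\delta-\kappa$, and $\xi=0$. Taking $\alpha$ and $\alpha'$ to be identities gives the uniqueness in Item (1).

For Item (3): This follows from $\log(e^{\theta_1}\otimes e^{\theta_2})=\theta_1\otimes1+1\otimes\theta_2$.
\end{proof}

\subsection{Convergent group algebras}\label{ssec:algebras}
Assume now that $f$ is an isomorphism. The following algebras are a variant of the convergent group rings of Litt \cite{Litt}.

\begin{construction}\label{construction:algebra}
Let $J\subset\Zp[[\pi]]$ be an open two-sided ideal containing $p$. Let $F^k$ be the closure of $\sum_{i+2j\ge k}p^jJ^i$, so that $F^1=J$. Each $F^k$ is open. Indeed, $J$ contains the augmentation ideal of an open normal subgroup $\pi_0$, and $\rH^1(\pi_0,\Fp)$ is finite by Scholze's theorem. Let $A_J$ be the separated completion of $\Zp[[\pi]][\frac1p]$ with respect to
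\[v(y)=\sup\{k/2-j\mid p^jy\in F^k\}.\]
This is a Banach algebra, possibly zero, with valuations in $\frac12\bZ$. The contractive homomorphisms from $A_J$ to a Banach algebra correspond to the continuous homomorphisms $\rho$ from $\pi$ to the units of its unit ball such that $v(\rho(J))\ge\frac12$. The unit ball $\Lambda_J$ of $A_{J,L}$ is a coefficient algebra. We write $\rho_J:\pi\to\Lambda_J^\times$ for the tautological homomorphism.
\end{construction}

Let $Q$ be the image of $\pi$ in the finite ring $\Zp[[\pi]]/J$. We work in one of the following two settings, and call $J$ \emph{admissible} if it satisfies the condition stated there.
\begin{enumerate}
\item[(A)] We have $N\ge2\ell+8$. The condition is $\ell(Q)\le\ell$. We put
\[a=3,\qquad\beta=1,\qquad n=2\ell+6.\]
\item[(B)] We have $N=2$, $r\ge1$ and $p>4r+3$. The condition is that $(\sigma_1-1)\cdots(\sigma_r-1)=0$ in $\Zp[[\pi]]/J$ whenever the $\sigma_i$ lie in one Sylow $p$-subgroup of $Q$. We put
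\[a=1,\qquad\beta=\tfrac12+\tfrac52\kappa,\qquad n=1+(2r-1)\kappa.\]
\end{enumerate}
In both settings, \eqref{equ:parameters} holds and $n+\beta<N$. To see the latter in setting (B), note that $p\ge4r+5$, so that $(2r+2)\kappa\le\frac12$ and $n+\beta\le2-\frac12\kappa$. The intersection of two admissible ideals is admissible.

\begin{lem}\label{lem:admissible}
If $J$ is admissible, then $\pi\to(\Zp[[\pi]]/F^{2a})^\times$ has depth at most $n$.
\end{lem}
\begin{proof}
In setting (A), the successive quotients of $1+F^1\supset1+F^2\supset1+F^4\supset1+F^6$ are elementary abelian. So the image $Q_1$ of $\pi$ has $\ell(Q_1)\le\ell+3$, and Proposition \ref{prop:depth}(1) applies.

In setting (B), the ring $\Zp[[\pi]]/F^2$ has characteristic $p$. Let $I$ be the span of the elements $\sigma-1$, for $\sigma$ in a Sylow $p$-subgroup of the image of $\pi$. Then $I^r\subset J/F^2$, so $I^{2r}=0$. Proposition \ref{prop:depth}(2) applies with $k=2r$.
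\end{proof}

In particular, the isomorphism $\pi'^{[n]}\cong\pi^{[n]}$ gives a bijection $J\mapsto J'$ between the admissible ideals for $\pi$ and for $\pi'$. It identifies the corresponding finite rings.

\begin{prop}\label{prop:g}
For admissible $J$, there is a nearly rational isomorphism of Banach algebras $g_J:A_{J',L}\to A_{J,L}$ with the following property: for every coefficient algebra $\Lambda$ and every $\rho:\pi\to\Lambda^\times$ with $v(\rho(J))\ge\frac12$, we have $f^*\rho=\rho\circ g_J$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:admissible} and Proposition \ref{prop:existence}, $f^*\rho_J$ exists. Modulo $p^{a'}$ it is given by the composite
\begin{equation}\label{equ:rational}
\Zp[[\pi']]\to\Zp[[\pi^{[n]}]]\to\Zp[[\pi]]/F^{2a}\to\Lambda_J/p^{a'}.
\end{equation}
As $a'>\frac12$, it sends $J'$ into $p^{1/2}\Lambda_J$. So it defines a contractive homomorphism $g_J:A_{J',L}\to A_{J,L}$. The formula for $f^*\rho$ follows from functoriality in $\Lambda$.

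In the same way, $f^{-1}$ gives a contractive homomorphism $g'$ in the other direction. The composite $g_Jg'$ corresponds to the representation
\[g_J\circ(f^{-1})^*\rho_{J'}=(f^{-1})^*(g_J\circ\rho_{J'})=(f^{-1})^*f^*\rho_J=\rho_J.\]
So $g_Jg'=1$. Likewise $g'g_J=1$, and $g_J$ is an isometric isomorphism.

Put $E^k=p^{k/2}\Lambda_J\cap(A_J+p^{k/2+\delta}\Lambda_J)$. These are closed subgroups with $E^kE^l\subset E^{k+l}$ and $p\in E^2$. Since $a'=\frac12+\delta$, the description \eqref{equ:rational} shows that $g_J$ maps $\Zp[[\pi']]$ into $E^0$ and $J'$ into $E^1$. Hence it maps the $k$-th step of the filtration of $\Zp[[\pi']]$ into $E^k$. By the definition of the valuation on $A_{J'}$, this means that $g_J$ is nearly rational.
\end{proof}

\begin{thm}\label{thm:algebras}
For admissible $J$, the mean $h_J:A_{J'}\to A_J$ of $g_J$ is an isometric isomorphism of Banach algebras over $\Qp$. These isomorphisms commute with
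\begin{enumerate}
\item the natural maps $A_{J_1}\to A_{J_2}$, for admissible $J_1\subset J_2$;
\item the coproducts $A_{J_3}\to A_{J_1}\hot A_{J_2}$, $\sigma\mapsto\sigma\otimes\sigma$, for admissible $J_1,J_2,J_3$ such that $J_3$ is the kernel of the diagonal map to $\Zp[[\pi]]/J_1\otimes\Zp[[\pi]]/J_2$;
\item the augmentation $A_J\to\Qp$, if $J$ annihilates the trivial representation $\Fp$.
\end{enumerate}
\end{thm}
\begin{proof}
The $g_J$ commute with units and multiplications. They commute with the listed maps by Proposition \ref{prop:g}, because $f^*$ respects tensor products and the trivial representation. All these maps are defined over $\Qp$, so Lemma \ref{lem:mean}(2) and (3) apply.
\end{proof}

\subsection{Cohomological comparison}

\begin{prop}\label{prop:Betti}
Let $J$ be admissible and let $\rho:A_J\to\Mat_s(\Qp)$ be a contractive homomorphism. Then $\dim\rH^i(X,\rho)=\dim\rH^i(X',\rho\circ h_J)$ for all $i$.
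\end{prop}
\begin{proof}
Write $A=A_J$ and $u=g_Jh_J^{-1}$. This is an automorphism of $A_L$ with $v(u-1)\ge\delta$ and $\lambda(\log u)=0$.

\textbf{Step 1.} The graded ring $\bigoplus F^k/F^{k+1}$ is generated by $p$ and by its finite pieces of degree $0$ and $1$. So $A$ is a quotient, with the residue norm, of a free non-commutative Tate algebra on finitely many generators of valuation $0$ or $\frac12$. Replace each generator by a generic $s\times s$ matrix whose entries have that valuation, and divide by the entries of the relations. We obtain an affinoid algebra $B$ which, with its residue norm, is universal among commutative Banach algebras with a contractive homomorphism $\rho_B:A\to\Mat_s(B)$.

There is an automorphism $u_B$ of $B_L$ with $u_B\circ\rho_B=\rho_B\circ u$. Looking at the generators, we see that $v(u_B-1)\ge\delta$. The operator $\log u_B$ is a derivation, and $\log(u_B)\circ\rho_B=\rho_B\circ\log u$. So $\lambda(\log u_B)$ is a bounded derivation of $B$ which kills the generators, and it is zero. Hence the mean of $u_B$ is the identity.

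\textbf{Step 2.} Let $Y\to X$ be a finite Galois covering with group $Q$. By Scholze's theorem, $\RG(Y,\bZ/p^j)$ has finite cohomology and finite Tor-dimension over $(\bZ/p^j)[Q]$, so it is perfect. It computes the cohomology of every $(\bZ/p^j)[Q]$-module by the projection formula. Apply this to the reductions of $\rho_B$ modulo $p^j$ and pass to the limit. We find that $\RG(X,\rho_B)$ is a perfect complex over $B$, whose formation commutes with specialization at $L$-points.

Fix $i$ and $k$. It follows that the points $\rho$ with $\dim\rH^i(X,\rho)\ge k$ form the zero set of a radical ideal $\mathfrak a\subset B$. Likewise, the points with $\dim\rH^i(X',\rho\circ h_J)\ge k$ form the zero set of a radical ideal $\mathfrak a'\subset B$. In characteristic $0$, the ideals $\mathfrak a_L$ and $\mathfrak a'_L$ are still radical.

\textbf{Step 3.} For every $L$-point $\rho$, we have $f^*\rho=(\rho\circ u)\circ h_J$. By Proposition \ref{prop:cohomology} and the Nullstellensatz, $u_B$ restricts to an isomorphism $\mathfrak a'_L\to\mathfrak a_L$. This restriction is nearly rational, because for $y\in\mathfrak a'$ the element $\lambda(u_B(y))$ lies in $\mathfrak a$ and approximates $u_B(y)$ to the required order. Apply Lemma \ref{lem:mean}(2) to the inclusions of $\mathfrak a'$ and $\mathfrak a$ into $B$. It shows that the mean of $u_B$ maps $\mathfrak a'$ onto $\mathfrak a$. By Step 1, $\mathfrak a'=\mathfrak a$.
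\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[\textbf{Proof of Theorems \ref{thm:p2} and \ref{thm:tensor}}]
We use setting (B) for the first theorem and setting (A) for the second. Let $\bL$ be an object of the category in question. The annihilator of $\bL/p$ is admissible. In setting (B), this holds because a $p$-group acts on $\bL/p$ by unitriangular matrices of size at most $r$.

For admissible $J$, an action of $\pi$ on $\bL$ with $J\bL\subset p\bL$ is the same as a contractive action $\rho$ of $A_J$. The $\pi$-equivariant maps are the $A_J$-linear ones. Let $\bL'$ be the same module with the action $\rho\circ h_J$. By Theorem \ref{thm:algebras}, this does not depend on $J$, it is functorial, and it commutes with the tensor products that stay within the category.

For $\sigma\in\pi'$, we have
\[\rho(h_J\sigma)\equiv\rho(g_J\sigma)\equiv\bar\rho(f_*\sigma)\]
modulo the maximal ideal of $\cO_L$. The outer terms have entries in $\Zp$ and $\Zp/p^a$, so they agree modulo $p$. Thus $\bL/p$ and $\bL'/p$ correspond under $\pi'^{[n]}\cong\pi^{[n]}$, which gives Item (2). In particular $\bL'$ lies in the required category, and the maps $h_J^{-1}$ provide an inverse functor. Item (3) is Proposition \ref{prop:Betti}.

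In setting (A), every tensor construction on $\bL$ lies in the category. A subspace of such a construction is stable under $\pi$ if and only if it is stable under $A_J$, for a suitable admissible $J$, and hence if and only if it is stable under $\pi'$. By Chevalley's theorem, the two Zariski closures coincide.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:Lie}}]
We use setting (A) with $\ell=\ell(G/H)+1\ge\ell(G/H^p)$. The construction of $\bL'$ above, and the proofs of Items (1) and (2), do not use finiteness of the rank. They apply to any $p$-adically completed free $\Zp$-module on which the action is continuous for the operator norm.

The exponential identifies the uniform group $H$ with its Lie lattice. In these coordinates the group law is the Campbell--Hausdorff series, which is given by restricted power series over $\Zp$ \cite[Ch.~9]{DDMS}. Let $M$ be the algebra of functions $G\to\Zp$ which are given on each coset of $H$ by a restricted power series over $\Zp$. Then $G$ acts on $M$ by left and by right translations, and $H^{p^j}$ acts trivially on $M/p^j$. The $\Zp$-points of $M$ are the elements of $G$, and its $\Fp$-points are those of $G/H^p$. Hence left translation identifies $G$ with the group of algebra automorphisms of $M$ which commute with all right translations. Moreover, $G/H^p$ acts faithfully on $M/p$.

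So a continuous homomorphism $\pi\to G$ is the same as a continuous action of $\pi$ on $M$ for which the multiplication $M\hot M\to M$ and all right translations are equivariant. For such an action, the annihilator of $M/p$ is admissible. Our tensor equivalence is the identity on modules and maps, so it matches these actions of $\pi$ with those of $\pi'$. This is the desired bijection, and it commutes with conjugation by functoriality.

By Item (2), corresponding homomorphisms have the same image in $G/H^p$. The group $H^p$ is the Frattini subgroup of the normal subgroup $H$, so it lies in the Frattini subgroup of $G$. Therefore one homomorphism is surjective if and only if the other is.
\end{proof}

\end{document}
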